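# Does a Crystalline Surface with a Disordered Substrate Stay Super-Rough at Positive Temperature?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest-neighbour discrete Gaussian surface on a uniformly disordered substrate, on an $L\times L$ square lattice. We prove that at positive temperature its height-height correlation equals $\frac1{8\pi^2}\log^2 d+O(\log d)$, uniformly for all sizes up to $L=\exp(\mathrm{const}\cdot T^{-1/66})$. The proof rests on a deletion-contraction identity which, up to exponentially small errors, is the same at positive and at zero temperature. The limit $L\to\infty$ at fixed $T$ is not covered.

## 1 Introduction

The simulations of Marinari, Monasson and Ruiz-Lorenzo [1] gave evidence that a surface grown on a disordered substrate is *super-rough* at low temperature: its squared height differences grow like the squared logarithm of the distance. Later numerical and field-theoretic work has supported this picture. We know of no proof of a $\log^2$ term for their model at positive temperature, and here we give one on a very wide range of scales.

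The system is the following. On $\Lambda=\{1,\dots,L\}^2$, with $L\ge8$ and $N=L^2$ sites, the height is $h_x=n_x+\rho_x$. The $n_x$ are integers, and the quenched $\rho_x$ are independent and uniform in $(-\frac12,\frac12)$. The Hamiltonian is

$$\frac\kappa2\,\mathcal E(h),\qquad \mathcal E(h)=\sum_{\text{edges }xy}(h_x-h_y)^2 .$$

Boundary conditions are free, and heights are taken modulo a global integer shift. We write $\beta=\kappa/T$, $\Delta$ for the positive Laplacian of $\Lambda$, and $h^0$ for the ground state. The symbol $\mathbb E$ averages over both the substrate and the thermal noise, and

$$C(a,b)=\mathbb E\,(h_a-h_b)^2,\qquad d=|a-b| .$$

Two theories describe the region $T<T_R=\kappa/\pi$. The renormalization group [2] predicts $C\simeq \frac{\mathcal A}{4\pi^2}\log^2d$. With $\tau=1-T/T_R$, the amplitude is $\mathcal A=2\tau^2$ at one loop [3] and $\mathcal A=2\tau^2-2\tau^3+O(\tau^4)$ at two loops [4,5]. The Gaussian variational approach [6] predicts instead $C\simeq\pi^{-2}\log d$.

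Numerical ground states [7,8] and exact sampling of a related dimer model [5] favour the first answer. On the rigorous side, Garban and Sepúlveda [9] proved a logarithmic lower bound at high temperature and recorded super-roughness as a conjecture.

Our result is the following.

**Theorem.** *There are absolute constants $A_0,A$ such that the following holds whenever $\kappa/T\ge A_0(\log L)^{66}$. For every $g$ with $\sum_xg_x=0$,*

$$\bigl|\,\mathbb E(g\cdot h)^2-\mathbb E(g\cdot h^0)^2\,\bigr|\le A\;g\cdot\Delta^{-1}g. \tag{1}$$

*For $a,b$ in the central square of side $L/4$ and $d\ge2$,*

$$\Bigl|\,C(a,b)-\frac{\log^2d}{8\pi^2}\,\Bigr|\le A\log d. \tag{2}$$

The difficulty lies in (1). A direct estimate keeps a thermal sample equal to the ground state only while $L^2\ll\kappa/T$. Larger samples contain many excitations, and the ground state is known numerically to be chaotic under small perturbations [8]. We therefore compare covariances, and only compare configurations on small reduced networks.

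The theorem falls short of the full conjecture: at fixed $T$ it covers a finite, although stretched-exponentially large, range of sizes. It does not reach the temperatures simulated in [1]. We have not optimized the exponent 66.

Below, $A$ denotes absolute constants that may change from line to line, and $X\lesssim Y$ means $X\le AY$. The dual graph is $\Lambda^*$. Its outer face $o$ is drawn as a ring around the box, which we call the boundary.

## 2 The Ground State

We first compute the reference value in (1). Modulo constants, $h^0$ is uniform on a Voronoi cell. Hence $\Delta h^0$ is uniform on

$$P=\{q:\ q\cdot n\le\tfrac12\mathcal E(n)\ \text{ for all integer } n\}.$$

By the max-flow min-cut theorem, $P$ is the set of divergences of flows $\phi$ with $|\phi_e|\le\frac12$. Such zonotopes are known to be tiled by parallelepipeds indexed by spanning trees [10]. In the plane the tiling is obtained as follows.

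Flows with the same divergence differ by the gradient of a function on the faces that vanishes at $o$. The bounds on $\phi$ are difference constraints on this function, so it has a largest admissible choice. For almost every $q$, the saturated constraints form a spanning tree of $\Lambda^*$, along which $\phi=\frac12$ in the direction of $o$. Conversely, every admissible flow of this form is the largest one.

The remaining edges form a spanning tree of $\Lambda$, and the map from their flows to $q$ preserves volume. So the tree is uniform, and its flows are independent and uniform in $(-\frac12,\frac12)$.

Given $f$, let $\alpha(z,z')$ be the gradient of $f$ across the oriented dual edge $zz'$. It is antisymmetric, and $\sum_{z'}\alpha(z,z')=0$. Then

$$f\cdot\Delta h^0=\tfrac12\sum_z\alpha(z,\mathrm{parent}(z))+\text{remainder},$$

where the remainder is conditionally centred, with variance at most $\mathcal E(f)/12$.

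By the directed matrix-tree theorem, the Laplace transform of the sum is $\det\Delta_t/\det\Delta_0$. Here $\Delta_t$ is the dual Laplacian with rates $e^{t\alpha(z,z')}$, grounded at $o$. At $t=0$ its first derivative is $-\alpha$, and its second derivative is the Laplacian with conductances $\alpha^2$. Differentiating $\log\det\Delta_t$ twice gives, with $G=\Delta_0^{-1}$,

$$\mathbb E(f\cdot\Delta h^0)^2=-\tfrac14\sum_{z,w}B(z,w)B(w,z)+O(\mathcal E(f)), \tag{3}$$

$$B(z,w)=\sum_{z'\sim z}\alpha(z,z')\,[G(z',w)-G(z,w)].$$

Take $f=\Delta^{-1}(\delta_a-\delta_b)$, so that $\mathcal E(f)\lesssim\log d$. Let $r=1+\mathrm{dist}(z,\{a,b\})$. The asymptotics of the planar potential kernel [11] and the method of images give

$$|\nabla f(z)|\lesssim\frac d{(1+|z-a|)(1+|z-b|)},\qquad|\nabla_zG(z,w)|\lesssim\frac1{1+|z-w|}.$$

Summing over dyadic shells, the terms of (3) with $|z-w|\ge r/4$ or $r\ge d/4$ contribute $O(\log d)$. For the other terms with $z$ near $a$ we use

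$$\nabla f(z)=-\frac{z-a}{2\pi|z-a|^2}+O(r^{-2}+d^{-1}),\qquad\nabla_zG=-\frac{z-w}{2\pi|z-w|^2}+O(|z-w|^{-2}+L^{-1}),$$

and similarly near $b$. If $\vec\alpha$ is $\nabla f(z)$ rotated by a right angle, the leading term of $-B(z,w)B(w,z)$ is

$$\frac{[\vec\alpha\cdot(z-w)]^2}{\pi^2|z-w|^4}.$$

Its sum over $w$ is $\pi^{-1}|\vec\alpha|^2(\log r+O(1))$, and all errors add up to $O(\log d)$. Therefore

$$\mathbb E(h^0_a-h^0_b)^2=2\int_1^d\frac{\log r}{4\pi}\,\frac{2\pi r\,dr}{(2\pi r)^2}+O(\log d)=\frac{\log^2d}{8\pi^2}+O(\log d). \tag{4}$$

Thus (2) follows from (1).

## 3 The Reduction of the Thermal Problem

### General networks

We need the same model on any finite connected multigraph $H$ with conductances. Let $K$ be its Laplacian, so that the Boltzmann weight is $e^{-h\cdot Kh/2}$. Let $D_H$ be its weighted number of spanning trees. For $\Lambda$ all conductances equal $\beta$.

We study the force $q=Kh$. Fix a root vertex, let $dq$ be Lebesgue measure on the other coordinates, and put

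$$Z_H(q)=\sum_{n:\;n_{\rm root}=0}e^{-n\cdot Kn/2-q\cdot n}.$$

**Lemma 1.**

1. *Under $\mathbb E$, $q$ has the even density $1/(D_HZ_H(q))$.*
2. *$\mathbb E\,e^{\pm q_x}=e^{K_{xx}/2}$.*
3. *If $H$ has $k$ vertices and all conductances are at least $c_0$, a thermal sample differs from the ground state with probability at most $2k/c_0$.*

*Proof.* Since the substrate is uniform, $h$ has density $e^{-h\cdot Kh/2}/\sum_ne^{-(h+n)\cdot K(h+n)/2}=1/Z_H(Kh)$. The Jacobian is $D_H$, which gives 1.

For integer $m$ we have $Z_H(q+Km)=Z_H(q)\,e^{q\cdot m+m\cdot Km/2}$. Taking $m=\pm\delta_x$ and integrating gives 2.

The same relation makes $\log Z_H-\frac12q\cdot K^{-1}q$ periodic, so its Hessian has mean zero. Hence the mean thermal covariance is $K^{-1}$; this is the statistical tilt symmetry [12]. Two thermal samples therefore differ across a given edge with probability at most $2/c_0$. Summing over a spanning tree, they differ somewhere with probability at most $2k/c_0$. The largest Gibbs weight is at least the sum of the squared weights, which gives 3. ∎

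Fix $c_0=\sqrt\beta$ and two *marked* sites $x,y$ at graph distance at least 3. Define

$$\Theta_H=-\mathbb E\,q_xq_y ,$$

and let $\Theta_H^0$ be the same quantity for the ground state, where $|q_x|\le K_{xx}/2$. All our networks have conductances at least $c_0$ and $K_{xx},K_{yy}\le4\beta$. Lemma 1 then gives

$$\mathbb E\,q_x^2\lesssim\beta^2,\qquad|\Theta_H-\Theta_H^0|\lesssim\beta^2k/c_0 . \tag{5}$$

### The two-terminal identity

Write $H/uv$ for $H$ with $u$ and $v$ identified, and put $\eta=e^{-c_0/2}$.

**Lemma 2.** *Let $H=H'\cup\Gamma$, where the two parts share only the unmarked vertices $u,v$, and $H'$ contains an edge $uv$.*

1. *If $x,y\in H'$, then*
$$\Theta_H=(1-p)\,\Theta_{H'}+p\,\Theta_{H'/uv}+O(\beta^2\eta),\qquad p=D_\Gamma D_{H'/uv}/D_H .$$
2. *If $x\in H'$ and $y\in\Gamma$, then $\Theta_H=O(\beta^2\eta)$.*

*Both statements hold for $\Theta^0$ with no error. Here $D_\Gamma=0$ if $\Gamma$ is disconnected.*

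*Proof.* Take $v$ as the root and put $X=q_u$. Let $q',q''$ be the forces on the interior vertices of $H',\Gamma$. Summing first at fixed $n_u=j$,

$$Z_H=\sum_jZ'_j(q')\,Z^\Gamma_j(q'')\,e^{-Xj},\qquad Z'_0=Z_{H'/uv},\qquad Z^\Gamma_0=Z_{\Gamma/uv}.$$

Both sequences are log-concave in $j$. To see this, let $S(i,j)$ be the weight of one part with $(n_u,n_v)=(i,j)$. The Boltzmann weights satisfy $W(n\vee n')W(n\wedge n')\ge W(n)W(n')$, and the four functions theorem [13] extends this inequality to sets of configurations. Thus

$$S(j,-1)\,S(j-1,0)\le S(j,0)\,S(j-1,-1).$$

A global shift turns this into $S(j+1,0)S(j-1,0)\le S(j,0)^2$.

The edge $uv$ supplies a further Gaussian factor. So $t_j=Z'_jZ_j^\Gamma/(Z'_0Z^\Gamma_0)$ satisfies $t_{j+1}t_{j-1}\le e^{-c_0}t_j^2$. We claim that

$$\int\frac{dX}{\sum_jt_je^{-Xj}}=\ell+O(\eta),\qquad\ell=-\log(t_1t_{-1})\ge c_0 . \tag{6}$$

Shift $X$ so that $t_{\pm1}=e^{-\ell/2}$. On $X\ge0$ put $s=e^{X-\ell/2}$. Keeping only $1+s$ in the denominator gives $\ell/2+O(\eta)$. For $s\le e^{c_0/2}$ the omitted terms are at most $2s^2e^{-c_0}+2e^{-X-\ell/2}$, and they change the integral by $O(\eta)$. The range $s>e^{c_0/2}$ contributes at most $\eta$. The half-line $X\le0$ is identical, which proves (6).

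The length splits as $\ell=\ell'(q')+\ell^\Gamma(q'')$, so

$$D_H\Theta_H=-\iint q_xq_y\,\frac{\ell'(q')+\ell^\Gamma(q'')+O(\eta)}{Z'_0(q')\,Z_0^\Gamma(q'')}\,dq'dq'' . \tag{7}$$

In case 2 the two main terms vanish, because $1/Z'_0$ and $1/Z_0^\Gamma$ are even.

In case 1 we use

$$\int\frac{dq''}{Z_0^\Gamma}=D_{\Gamma/uv},\qquad\int\frac{\ell^\Gamma\,dq''}{Z_0^\Gamma}=D_\Gamma .$$

The first identity is Lemma 1. For the second, add to $\Gamma$ an edge $uv$ of conductance $c$, whose tree weight is $D_\Gamma+cD_{\Gamma/uv}$, apply (6), and let $c\to\infty$. Now (7), together with its version for empty $\Gamma$, gives

$$D_H\Theta_H=D_{\Gamma/uv}D_{H'}\Theta_{H'}+D_\Gamma D_{H'/uv}\Theta_{H'/uv}+\text{error}.$$

In both cases the error is $O(\beta^2\eta D_{H/uv})$, by (5). Since $D_{H/uv}\le D_H/c_0$ and $D_H=D_{\Gamma/uv}D_{H'}+D_\Gamma D_{H'/uv}$, the claims follow.

Finally, multiply all conductances by $\lambda$. This leaves $p$ unchanged, and $\lambda^{-2}\Theta\to\Theta^0$ as $\lambda\to\infty$ by (5). ∎

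Call $H$ *split* if $x$ is separated from $y$ by one unmarked vertex or by two adjacent unmarked vertices. In the first case $Z_H$ factorizes, and in the second Lemma 2 applies. So a split network has $\Theta_H=O(\beta^2\eta)$ and $\Theta_H^0=0$.

### The random reduction

Replace each edge of $\Lambda$ that does not touch $x$ or $y$ by two parallel edges, of conductances $c_0$ and $\beta-c_0$. Then repeat the following step.

Take adjacent unmarked vertices $u,v$. Let $\Gamma$ consist of

- all the edges $uv$, except one of conductance $c_0$;
- all the components of $H\setminus\{u,v\}$ that contain neither $x$ nor $y$, with their edges to $u$ and $v$.

If $\Gamma$ has an edge, replace $H$ by $H'/uv$ with probability $p$, and by $H'$ otherwise. Discard loops.

Adjacent unmarked vertices always keep an edge of conductance $c_0$, and $H\setminus\{x,y\}$ stays connected. We stop when $H$ is split or no step is possible. Every step removes an edge, so there are at most $4N$ steps. The probabilities are the same for $\Theta$ and $\Theta^0$, hence

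$$\Theta_\Lambda-\Theta_\Lambda^0=\mathbf E\,[\Theta_H-\Theta_H^0]+O(N\beta^2\eta), \tag{8}$$

where $\mathbf E$ averages over the final network.

The process can be driven by one weighted spanning tree $\mathcal T$ of the initial network, which projects to a uniform spanning tree of $\Lambda$. Indeed, $p$ is the probability that $\mathcal T$ joins $u$ to $v$ inside $\Gamma$. Given $\mathcal T\cap\Gamma$, the rest is the weighted spanning tree of the new network.

The tree edges found in the successive $\Gamma$'s form a spanning forest $F$ of $\Lambda$. Its $k$ *clusters* correspond to the vertices of the final $H$, and $x$ and $y$ are singletons. Two clusters are adjacent in $\Lambda$ exactly when they are adjacent in $H$, because every discarded edge becomes a loop or is parallel to a retained edge.

Let $\mathcal W\subset\Lambda^*$ be the set of dual edges between different clusters. Its vertices of degree at least 3 are *junctions*, and the paths between them are *walls*. Euler's formula allows at most $2k$ junctions and $3k$ walls.

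Suppose the final $H$ is not split. Then it has no cut vertex. Indeed, $x$ and $y$ are not cut vertices, and an unmarked cut vertex would have an unmarked neighbour on the side of $x$ and $y$, allowing another step. For the same reason no adjacent unmarked pair disconnects $H$. Planar duality gives the following properties.

- **(P1)** $\mathcal W\setminus o$ is connected, and every edge of $\mathcal W$ lies on a cycle.
- **(P2)** If two edges cut $\mathcal W$ into two parts that both contain a junction, then these edges border $x$ or $y$.
- **(P3)** Each of $x,y$ touches a junction other than $o$, since its neighbours do not all lie in one cluster.

Let $\mathsf t$ count spanning trees, and define

$$w(\mathcal W)=\mathsf t(\Lambda^*/\mathcal W)/\mathsf t(\Lambda^*).$$

The numerator is the number of forests with the given clusters.

The forest $F$, together with the parallel copies it uses, determines the whole history. The other $k-1$ edges of $\mathcal T$ form a spanning tree of $H$. So the probability of $F$ is at most $\beta^{N-k}D_H/(\beta^{N-1}\mathsf t(\Lambda))$.

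An unsplit final $H$ has at most 8 edges of conductance $\beta$, and at most $3k$ others, all of conductance $c_0$. With $\varepsilon=c_0/\beta$ we obtain

$$\mathbf P(\text{the process ends unsplit with }\mathcal W)\le A^k\varepsilon^{(k-9)_+}\,w(\mathcal W). \tag{9}$$

## 4 The Counting of the Walls

We must now sum (9). Distances in this section are in the sup norm.

We use Wilson's theorem [14]: in a uniform spanning tree rooted at $o$, the paths from successive vertices to the part already revealed are loop-erased random walks stopped on that part.

We also use an escape bound. For any set of faces $S\ni o$ and any square $Q$ of side $s$,

$$\sum_{z\in S\cap Q}\ \sum_{z'\sim z}\mathbf P_{z'}\bigl(\text{the walk reaches distance } s/2 \text{ from } z \text{ before hitting } S\bigr)\lesssim1. \tag{10}$$

To see this, divide $Q$ into squares of side $s/8$. Each contributes at most the effective conductance across a square annulus of fixed aspect ratio.

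### Walls are rarely crowded

Place *marks* at all junctions and at $m$ further faces of $\mathcal W$. The marks and $o$ cut $\mathcal W$ into *arcs*, and the boundary counts as one more arc.

For a dyadic square $Q$ of side at most $2L$, let $Q^+$ be the concentric square 20 times larger. Call $Q$ *crowded* if $Q^+$ meets two arcs. The *crowding* is the number of pairs formed by a crowded square $Q$ and an arc meeting $Q^+$.

Call $\mathcal W$ *good* if its crowding is at most $A_1(k+m)\log^2N$ for every $m$ and every choice of the extra marks.

**Lemma 3.** *For a suitable absolute $A_1$, the final $\mathcal W$ is good with probability $1-O(N^{-20})$.*

*Proof.* The argument is of a type familiar from [15]. Fix a sequence of $i$ faces and reveal their paths in the dual tree in order. At a fixed dyadic scale, count for each path the squares $Q$ such that $Q^+$ meets both this path and either the boundary or an earlier path.

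Whenever the walk visits such a $Q^+$, it has probability bounded below of hitting the revealed set, which is connected to the boundary, before visiting more than $O(1)$ further squares. The count is thus dominated by a constant times a sum of $i$ geometric variables. It exceeds $Ai\log N$ with probability at most $N^{-30i}$.

Take a union bound over the at most $N^i$ sequences, over $i$, and over the scales. With the stated probability, the count summed over scales is $\lesssim i\log^2N$ for all sequences at once.

Now $\mathcal W$ consists of edges of the dual tree and $k-1$ other edges. List the marks, the ends of those edges, and the branch points of their paths to $o$. Put each face before those upstream of it. The list has $O(k+m)$ entries, and different arcs use different revealed paths. In a crowded square all paths but the earliest are counted. The $k-1$ extra edges add $O(k\log N)$. ∎

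### The total weight of good wall sets

Let $J$ be the set of junctions other than $o$.

**Lemma 4.** *Let $Q$ be a dyadic square of side $R$. Consider the good sets $\mathcal W$ with $k$ clusters that satisfy (P1)–(P3) for some $x,y$, and for which $J$ meets $Q$ and $R\le\operatorname{diam}J<2R$. Then*

$$\sum_{\mathcal W}w(\mathcal W)\le(A\log^2N)^k\log^{13}N .$$

*Proof.* Put $M=k\log^2N$. We build $\mathcal W$ from one cycle by adding paths.

*Step 1: the first cycle.* By (P1), some wall $I$ avoiding $o$ has ends $z_1,z_2\in J$ at distance at least $R/3k$. Choose a cycle $\gamma\subset\mathcal W$ containing $I$. Let its diameter lie in $[s,2s)$ with $s$ dyadic, so that $R\lesssim ks$.

Take a square net of sites with spacing $\delta=\max(1,\lfloor s/AM\rfloor)$, restricted to distance $O(ks)$ from $Q$. We claim that $\gamma$ separates two neighbouring net points. This is clear if $\delta=1$.

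Otherwise, mark two faces of $\gamma$ at distance of order $s$, say horizontally. Let $\gamma_1\subset\gamma$ join them without passing through $o$. Each net column between the marks is crossed by $\gamma_1$ an odd number of times.

If all net points lay on one side of $\gamma$, the intervals of the column on the other side would have length at most $\delta$. By parity, one of them would have one end on $\gamma_1$ and the other on $\gamma\setminus\gamma_1$ or on the boundary. The crowding would then be $\gtrsim s/\delta$, which contradicts goodness for large $A$.

The sum of $w$ over the cycles separating two given sites is their effective resistance, which is $O(\log N)$. There are $O(k^2M^2)$ net points and $O(\log N)$ values of $s$. The possible cycles therefore have total weight $O(k^4\log^6N)$.

*Step 2: two marks.* Traverse $\gamma$ in a canonical way, and record a face each time it is at distance $\delta'=\max(1,R/10k)$ from the last recorded one.

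Suppose $n$ of the resulting disjoint subpaths start in one square of side $\delta'/10$. Mark their ends. They cross of order $n$ concentric squares spaced by $\delta'/n$, and on each of these at least half of them pass within $O(\delta'/n)$ of another. The crowding is then $\gtrsim n^2$, so goodness gives $n\lesssim M$. Hence $Q^+$ contains $O(k^2M)$ recorded faces.

Each of the two paths of $\gamma$ from $z_1$ to $z_2$ contains such a face or passes through $o$. We can thus choose two marks so that $z_1$ and $z_2$ are not interior to the same arc of $\gamma$. There are $O(k^6\log^4N)$ choices.

*Step 3: a new path can always be anchored.* Let $S\subset\mathcal W$ be the part already built, initially $\gamma$. An *ear* is a path of $\mathcal W\setminus S$ that starts on $S\setminus o$ and ends at its first subsequent visit to $S\cup\{o\}$. When an ear is added, its ends become marks. For the moment, arcs and crowded squares refer to $S$ and these marks.

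An ear with diameter in $[2^j,2^{j+1})$ *belongs* to the dyadic square of side $2^j$ that contains its first face. We claim that if $S\ne\mathcal W$, some ear belongs to a crowded square.

Ears exist by (P1). The claim holds if an ear joins two different arcs, or starts within distance 5 of a mark or of the boundary.

Otherwise, take an arc on which an ear starts. All ears starting on it also end inside it. The edge just before the first starting point and the edge just after the last one disconnect $\mathcal W$. Both parts contain a junction, by Step 2.

By (P2), the first of these edges lies on the dual cycle around $x$ or $y$. That cycle belongs to $\mathcal W$ and has at most four edges. Followed backwards, it can leave the arc only at the arc's end. The first starting point is therefore within distance 4 of a mark or of the boundary, a contradiction.

*Step 4: the encoding.* Keep a queue of squares, initially those crowded for $\gamma$. Remove the first square. If no ear belongs to it, record 0. Otherwise add one such ear and record 1. Then append every crowded square $Q'$ that has just become crowded, or for which $Q'^+$ meets the new ear.

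An ear that becomes available must touch the ear just added. So the queue always contains every crowded square to which an ear belongs. By Step 3, the procedure builds all of $\mathcal W$.

By goodness only $O(M)$ squares ever enter the queue, counted with repetitions. By Euler's formula at most $k$ ears are added. There are thus at most $(A\log^2N)^k$ possible records.

Let $\tilde w(S)$ be defined like $w(S)$, but with $S\cup\{o\}$ contracted to one vertex. By Wilson's theorem, adding an ear multiplies $\tilde w$ by the probability that the loop-erased walk from its second face traces the rest of it. By (10), these factors sum to $O(1)$ over the ears belonging to a given square.

For a fixed record, the square examined at each step is determined by the previous ears. Hence, for a fixed marked cycle,

$$\sum_{\mathcal W}\tilde w(\mathcal W)\le(A\log^2N)^k\,\tilde w(\gamma).$$

It remains to compare $w$ and $\tilde w$. They agree if $o\in S$. Otherwise $\tilde w(S)/w(S)$ is the effective resistance between $S$ and $o$. This gives $\tilde w(\gamma)\lesssim w(\gamma)\log N$.

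It also gives $w(\mathcal W)\lesssim M\tilde w(\mathcal W)$. Indeed, a face of $\mathcal W$ at distance about $2^j$ from the boundary lies in a crowded square of side $2^j$. By (10), each such square contributes $O(1)$ to the conductance between $\mathcal W$ and $o$.

Multiplying the factors from the four steps, and absorbing powers of $k$ into $A^k$, proves the lemma. ∎

### Proof of the Theorem

Put $f=K^{-1}g$, so that $g\cdot h=f\cdot q$ and $\beta^2\mathcal E(f)=g\cdot\Delta^{-1}g$. Since $\sum_xq_x=0$,

$$\mathbb E(g\cdot h)^2=\tfrac12\sum_{x\ne y}\Theta_\Lambda(x,y)\,(f_x-f_y)^2,$$

and likewise for the ground state. By (5), pairs at graph distance at most 2 contribute $O(\beta^2\mathcal E(f))$ to each sum.

For the other pairs we use (8). The accumulated errors, the split outcomes and the outcomes that are not good contribute at most

$$A\beta^2(N\eta+N^{-20})\,N^2\log N\;\mathcal E(f)\lesssim\beta^2\mathcal E(f).$$

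For the remaining outcomes we use (5) and (9). A wall set allows at most $k^2$ choices of $(x,y)$. In the setting of Lemma 4, (P3) puts both sites in $Q^+$. The resistance bound in $Q^+\cap\Lambda$ then gives

$$(f_x-f_y)^2\lesssim\log N\sum_{e\subset Q^+}(\nabla_ef)^2 .$$

Summing over $Q$ and over the $O(\log N)$ values of $R$, these outcomes contribute at most

$$\frac{\beta^2}{c_0}\,\mathcal E(f)\,\log^{15}N\sum_k\varepsilon^{(k-9)_+}(A\log^2N)^k\;\lesssim\;\frac{\log^{33}N}{\sqrt\beta}\,\beta^2\mathcal E(f).$$

The series converges because $\varepsilon\log^2N$ is small. For $\beta\ge A_0(\log L)^{66}$ the last expression is $O(\beta^2\mathcal E(f))$. This proves (1), and (2) follows from (4). ∎

## 5 Some Comments on the Variational Approach

The tilt symmetry used in Lemma 1 makes the mean thermal variance of $h_a-h_b$ exactly $T/\kappa$ times the effective resistance between $a$ and $b$. This is only logarithmic. The whole $\log^2$ term in (2) is therefore carried by the frozen profile $\langle h\rangle$.

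The variational solution [6] gives $C/\log d\simeq\pi^{-2}$ at every $T<T_R$. By (2), at each small positive temperature this ratio grows linearly in $\log d$, until it is of order $(\kappa/T)^{1/66}$. No description with a bounded logarithmic slope can hold uniformly at low temperature. This confirms, in that regime, the conclusion drawn numerically in [1].

In renormalization group units, (2) says $\mathcal A=\frac12$. This is the value at $\tau=1$ of the resummation $2\tau^2(1-\tau/2)^2$ suggested in [5]. Our theorem does not test its temperature dependence, since throughout our range a term $T^2\log^2d$ is smaller than the error $O(\log d)$.

## 6 Conclusions

The nearest-neighbour surface of [1] is super-rough at small positive temperature, with amplitude $1/8\pi^2$, on scales larger than any power of $1/T$. The reason is that the force covariance obeys almost the same deletion-contraction rule at positive and at zero temperature. Thermal effects survive only on the small irreducible networks left by the reduction.

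Two things prevent us from taking $L\to\infty$ at fixed $T$. The errors in Lemma 2 are exponentially small but extensive, and Lemma 4 loses a power of $\log L$ for every wall. Super-roughness in that limit remains open.
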